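\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Fr}{\mathrm{Fr}}
\begin{document}

\title{{\bf Solvable points on curves of genus one over global function fields (by means of Heegner points on Kummer twists)}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every curve of genus one over an algebraic extension of $\F_p(t)$ is shown to have a solvable point. This proves a conjecture of P\'al for all such fields, and in particular for all global function fields. The main step concerns a semistable elliptic curve with an odd number of bad places over a function field with constant field $\overline{\F}_p$. If $n$ is prime to an integer depending on the curve, then every element of order $n$ in its Tate-Shafarevich group is split by adjoining a single $n$-th root. No finiteness of Tate-Shafarevich groups is assumed.
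\end{abstract}

\section{Introduction.}

In 2004 P\'al [12] proved that curves of genus $0$, $2$, $3$ and $4$ have solvable points over every field. He also constructed curves of every genus $\ge 40$, over suitable fields, which have none. (Curves of a given genus are always smooth, projective and geometrically irreducible.) In genus one the canonical class has degree $0$, and there need not be any point of small degree. P\'al conjectured that a solvable point exists all the same, over every field. In [13] he records two nontrivial cases. The first is the theorem of \c{C}iperiani and Wiles [1], for curves over $\mathbb{Q}$ which have points over all the fields $\mathbb{Q}_p$ and whose Jacobians are semistable. The second is his own theorem for curves with a divisor of $p$-power degree over a complete discretely valued field with perfect residue field of characteristic $p$. \medskip

In this paper we prove the conjecture over all global function fields. We use the definition in [13]. If $F$ is a field, $F^{sol}$ is the maximal prosolvable Galois extension of the perfect closure of $F$, and a {\it solvable point} is a point with coordinates in $F^{sol}$. The {\it period} of a curve of genus one with Jacobian $E$ is the order of its class in $H^1(F,E)$. \bigskip

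\noindent {\bf Theorem 1.} {\it Let $p$ be a prime and $F$ an algebraic extension of $\F_p(t)$. Then every curve $C$ of genus one over $F$ has a solvable point. If the period of $C$ is prime to $p$, or if $p\le 3$, then no inseparable extension is needed: $C$ has a point in a finite Galois extension of $F$ with solvable group.} \bigskip

There is no hypothesis here on the local points of $C$, on the reduction of its Jacobian, or on the characteristic. I do not know of an earlier result of this kind over global function fields. \medskip

Theorem 1 will be deduced from a more precise statement. Put $k=\overline{\F}_p$. If $\bar F$ is a function field of one variable over $k$, we write $\Sha(E/\bar F)$ for the group of classes in $H^1(\bar F,E)$ which vanish over every completion of $\bar F$. \bigskip

\noindent {\bf Theorem 2.} {\it Let $E$ be a semistable elliptic curve over $\bar F$ with an odd number of places of bad reduction. Let $c\in\Sha(E/\bar F)$ have order $n$ prime to $p$, and assume that $\Gal(\bar F(E[\ell])/\bar F)$ is non-solvable for each prime $\ell\mid n$. Then $c$ splits over $\bar F(\sqrt[n]{f})$, for some $f\in \bar F^\times$.} \bigskip

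By Igusa's theorem [5], the condition on $\ell$ excludes only finitely many primes for a given $E$. The degree $n$ is the smallest possible for a splitting field. Clark [2, Question 15] asked whether a locally trivial curve of genus one over a number field always has an abelian point, and considered this unlikely. Theorem 2 answers the corresponding question over $\bar F$ affirmatively for the curves it covers. \medskip

To prove Theorem 2 we descend $E$ to a global field $F$ and let $K$ be the quadratic constant field extension of $F$, with conjugation $\tau$. For $f=g/g^\tau$, the field $L=K(\sqrt[n]{f})$ lies in a ring class field of $K$, and the twists of the $L$-function of $E/K$ by the characters of $\Gal(L/K)$ have sign $-1$. In Sections 2 and 3 we give conditions on $g$ under which a Selmer group of the corresponding twist $A$ of $E$ is cyclic, with a generator which accounts for $c$. If Heegner points give $A$ enough points of infinite order, then these points fill out the Selmer group, and $c$ splits over $L$. \medskip

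The difficulty is that a Selmer group only controls an eigenspace of Frobenius, while the Heegner point is governed by the generalized eigenspace. In Section 4 we let $g$ move in a family, keeping the Selmer group fixed, and find a member for which Frobenius is semisimple. Theorem 1 is derived in Section 5. \medskip

Several ingredients come from earlier work. The use of Heegner points to split elements of $\Sha$ is due to \c{C}iperiani and Wiles [1]. Shrinking a Selmer group around a given class is the method of Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer [3], who then appeal to the conjectured finiteness of $\Sha$. The twists $A$, their local conditions and the use of silent places follow Mazur and Rubin [8], [9]. Zeros forced by a quadratic constant field extension were exploited by Ulmer [20], and monodromy in families of twists by Katz [7] and Ulmer [19]. Our source of rational points is Qiu's Gross-Zagier formula for function fields [14].

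\section{Cutting down the Selmer group.}

In Sections 2--4 we keep the hypotheses of Theorem 2. A compositum of cyclic extensions of coprime degrees is cyclic, so by Kummer theory we may assume that $n=\ell^\nu>1$ is a prime power. Put $M=E[n]$. Let $\bar X$ be the curve with function field $\bar F$, let $g_X$ be its genus and $B$ the set of bad places, and put $b=|B|$ and $\bar U=\bar X-B$. We write $G_F$ for the absolute Galois group of a field $F$. Standard facts on \'etale and Galois cohomology can be found in [10] and [11]. \bigskip

\noindent {\bf Lemma 2.1.} {\it We have $\ell\ge5$, the $G_{\bar F}$-module $E[\ell]$ is absolutely irreducible, and some element of the commutator subgroup of $G_{\bar F}$ acts on $M$ as $-1$.} \medskip

\noindent {\it Proof.} The first two assertions hold because $GL_2(\F_2)$, $GL_2(\F_3)$ and all triangular groups are solvable. The commutator subgroup acts on $M$ through a non-solvable subgroup of $SL_2(\Z/n)$. This subgroup has even order, by Dickson's list of the subgroups of $SL_2(\F_\ell)$, and $-1$ is the only involution in $SL_2(\Z/n)$. $\square$ \bigskip

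By the {\it Kummer image} at a place $v$ we mean the image of $E(F'_v)/n$ in $H^1(F'_v,M)$, where $F'_v$ is the completion in question. At a good place it consists of the unramified classes. At a place of split multiplicative reduction, the Tate parametrization gives an exact sequence $0\to\mu_n\to M\to\Z/n\to0$, and the Kummer image is
$$\mathrm{im}\ H^1(F'_v,\mu_n)=\ker\big(H^1(F'_v,M)\to \Hom(G_{F'_v},\Z/n)\big).\eqno{(2.1)}$$
Let $S\subset H^1(\bar U,M)$ be the group of classes in $H^1(\bar F,M)$ which lie in the Kummer image at every place. It maps onto $\Sha(E/\bar F)[n]$. \bigskip

\noindent {\bf Lemma 2.2.} {\it $S$ is a free $\Z/n$-module of odd rank $4g_X-4+b$.} \medskip

\noindent {\it Proof.} Since $\bar U$ is affine and $E[\ell^j]$ has no invariants, $H^i(\bar U,E[\ell^j])=0$ for $i\ne1$. Hence $H^1(\bar U,E[\ell^\infty])$ is divisible, and its $\ell^j$-torsion is $H^1(\bar U,E[\ell^j])$. The sheaf $E[\ell]$ is tame, because $E$ is semistable. The Euler characteristic formula therefore shows that $H^1(\bar U,M)$ is free of rank $2(2g_X-2+b)$. By (2.1), $S$ is the kernel of the composite
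$$H^1(\bar U,M)\to\bigoplus_{v\in B}H^1(\bar F_v,M)\to\bigoplus_{v\in B}\Hom(G_{\bar F_v},\Z/n)\cong(\Z/n)^b.$$
The first map is onto, because $H^2_c(\bar U,M)$ is dual to $H^0(\bar U,M)=0$. The second is onto, because $\bar F_v$ has cohomological dimension $1$. $\square$ \bigskip

Write the rank as $2r+1$. Every element of $S$ is a multiple of a basis vector, so we can choose a basis $c_0,\dots,c_{2r}$ such that $c$ is the image of a multiple of $c_0$. It will suffice to split the image of $c_0$. \medskip

We now choose a power $q\equiv1$ (mod $n$) of $p$ with the following properties. \smallskip

1) $\bar X$ descends to a curve $X/\F_q$ and $E$ descends to $F=\F_q(X)$. \smallskip

2) The points of $B$ are $\F_q$-rational, and $E$ has split multiplicative reduction at each of them. \smallskip

3) Each $c_j$ comes from a class in $H^1(X-B,M)$ lying in the Kummer image at all $v\in B$. \smallskip

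\noindent For 3), note that once $c_j$ has been descended, its image in $\Hom(G_{F_v},\Z/n)$ is unramified, and so vanishes when $q$ is replaced by $q^n$. We fix an isomorphism $\mu_n\cong\Z/n$. \medskip

Since $M$ has no $G_{\bar F}$-invariants, the Hochschild-Serre sequence gives
$$H^1(U',M)=H^1(U'\otimes k,M)^{\Fr_Q}\eqno{(2.2)}$$
for every power $Q$ of $q$ and every dense open subset $U'$ of $(X-B)\otimes\F_Q$. Put $K=F\F_{q^2}$ and $\Gal(K/F)=\langle\tau\rangle$. By (2.2) and 3), the $n$-Selmer group of $E$ over $K$ is $S$, and $\tau$ acts trivially on it. \bigskip

\noindent {\bf Lemma 2.3.} {\it There are good places $\lambda_1,\dots,\lambda_r$ of $K$, lying over distinct places of $F$ which split completely in $K(M)$, such that the localization map
$$S\to\bigoplus_{i=1}^rH^1_{ur}(K_{\lambda_i},M)$$
is onto, with kernel $\langle c_0\rangle$.} \medskip

\noindent {\it Proof.} The classes $c_j$ restrict to a $G_K$-equivariant homomorphism $G_{K(M)}\to M^{2r+1}$. Suppose it is not onto. Then its image modulo $\ell$ is a proper submodule of $(M/\ell M)^{2r+1}$. By absolute irreducibility, this submodule is annihilated by a linear combination of the coordinates with integer coefficients $u_j$, not all divisible by $\ell$. Thus the nonzero class $\ell^{\nu-1}\sum u_jc_j$ restricts to $0$ on $G_{K(M)}$. This is impossible, since $\Gal(K(M)/K)$ contains $-1$ and therefore $H^1(\Gal(K(M)/K),M)=0$. \medskip

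The extension of $K(M)$ cut out by the $c_j$ is Galois over $F$, by 3). Let $P_1,P_2$ be a basis of $M$. By the Chebotarev theorem over $F$ we can choose $\lambda_i$ so that its Frobenius over $F$ lies in $G_{K(M)}$, and so that on this Frobenius $c_{2i-1}$ and $c_{2i}$ take the values $P_1$ and $P_2$ and the other $c_j$ vanish. Evaluation at Frobenius identifies $H^1_{ur}(K_{\lambda_i},M)$ with $M$, and the lemma follows. $\square$ \bigskip

At $\lambda=\lambda_i$ we have $H^1(K_\lambda,M)=\Hom(G_{K_\lambda},\Z/n)\otimes M$. The first factor is free of rank $2$. A basis consists of an unramified character $u$ of order $n$ and any character $\theta$ which is {\it totally ramified}, meaning that it maps inertia onto $\Z/n$. The local Tate pairing is
$$\langle\alpha\otimes P,\beta\otimes P'\rangle_\lambda=(\alpha,\beta)\,e_n(P,P'),\eqno{(2.3)}$$
where $e_n$ is the Weil pairing, written additively, and $(\ ,\ )$ is a perfect alternating pairing. In particular, $(u,\theta)$ is a unit and $\theta\otimes M$ is isotropic. \medskip

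Suppose that totally ramified characters $\theta_i$ are given at $\lambda_i$, for $i\le j$, and let $\theta_i^\tau$ be the conjugate character at $\tau\lambda_i$. Define $S_j\subset H^1(K,M)$ by the local conditions
$$\theta_i\otimes M\ \textrm{ at }\lambda_i,\qquad\theta_i^\tau\otimes M\ \textrm{ at }\tau\lambda_i\qquad(i\le j),\eqno{(2.4)}$$
together with the Kummer image at all other places. Then $S_0=S$. All these conditions are isotropic, and $S_j$ is the sum of its eigenspaces $S_j^+$ and $S_j^-$ for $\tau$. \bigskip

\noindent {\bf Proposition 2.4.} {\it The characters $\theta_1,\dots,\theta_r$ can be chosen so that $S_r=\langle c_0\rangle$.} \medskip

\noindent {\it Proof.} We use the reciprocity law $\sum_v\langle s,s'\rangle_v=0$. If $s$ and $s'$ lie in the same eigenspace for $\tau$, the terms at $\lambda_i$ and $\tau\lambda_i$ are equal. \medskip

We first show that $S_r^+=\langle c_0\rangle$ for any choice of the $\theta_i$. Clearly $c_0\in S_r^+$. If $s\in S_r^+$, reciprocity gives $2\sum_i\langle s,s'\rangle_{\lambda_i}=0$ for all $s'\in S$. By Lemma 2.3, the localization of $s$ at each $\lambda_i$ is then orthogonal to $u\otimes M$. It lies in $\theta_i\otimes M$, so it is $0$, by (2.3). Hence $s$ belongs to $S$ and to the kernel in Lemma 2.3. \medskip

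Next, $S_0^-=0$. Assume that $S_{j-1}^-=0$, and let $\theta$ be a totally ramified character at $\lambda_j$. We claim that one of the choices $\theta_j=\theta$ or $\theta_j=\theta+u$ gives $S_j^-=0$. If not, each choice gives an element of order $\ell$ in $S_j^-$. As $M$ has no invariants, these elements come from unique classes $s,s'\in H^1(K,E[\ell])^-$. The classes $s$ and $s'$ satisfy the analogous local conditions for $E[\ell]$. At good places this is clear. At bad places it follows from (2.1), because $\Hom(G_{K_v},\Z/\ell)\to\Hom(G_{K_v},\Z/n)$ is injective. At the places in (2.4) it holds because $\theta_i\otimes P$ has values in $E[\ell]$ only if $P\in E[\ell]$. \medskip

The localizations of $s$ and $s'$ at $\lambda_j$ are thus $\theta\otimes P$ and $(\theta+u)\otimes P'$, with $P,P'\in E[\ell]$. Both points are nonzero, since $S_{j-1}^-=0$. Reciprocity and (2.3), now for $E[\ell]$, give $e_\ell(P,P')=0$. After scaling $s'$ we may therefore assume that $P'=P$. Then $s'-s$ has the nonzero unramified localization $u\otimes P$ at $\lambda_j$, and it is also unramified at $\tau\lambda_j$. It yields a nonzero element of $S_{j-1}^-$, which is a contradiction. $\square$ \bigskip

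Fix such characters $\theta_i$. Let $\Sigma$ consist of $B$ and the places $\lambda_i,\tau\lambda_i$. Then $U_0=X-\Sigma$ is defined over $\F_q$. Put
$$N=2\ell\cdot|\mathrm{Aut}\,H^1(U_0\otimes k,M)|.$$
For a positive integer $m\equiv1$ (mod $N$), let $F_m=F\F_{q^m}$ and $K_m=F\F_{q^{2m}}$. Since $m$ is odd, the generator of $\Gal(K_m/F_m)$ extends $\tau$, and we denote it by the same letter. \bigskip

\noindent {\bf Lemma 2.5.} {\it Let $m\equiv1$ (mod $N$). Suppose that $s\in H^1(K_m,M)$ is unramified outside $\Sigma$, lies in the Kummer image above $B$, and satisfies (2.4) above all the places $\lambda_i,\tau\lambda_i$. Then $s\in\langle c_0\rangle$.} \medskip

\noindent {\it Proof.} The automorphisms $\Fr_{q^{2m}}$ and $\Fr_{q^2}$ of $H^1(U_0\otimes k,M)$ coincide. By (2.2), $s$ comes from a class over $K$ which is unramified outside $\Sigma$. The local degrees of $K_m/K$ are prime to $\ell$, so restriction is injective on the local groups $\Hom(G_{K_v},\Z/n)$ and $H^1(K_v,M)$. Hence the conditions (2.1) and (2.4) already hold over $K$, and the class lies in $S_r$. $\square$

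\section{Kummer twists and Heegner points.}

Let $m\equiv1$ (mod $N$). Call a good place $w$ of $K_m$ {\it silent} if its Frobenius has no nonzero fixed vector in $E[\ell]$. At such a place $H^0(K_{m,w},M)=0$. By local duality and the Euler characteristic formula, $H^1(K_{m,w},M)=0$ as well. If $w$ is silent, so is $\tau w$. \medskip

We say that $g\in K_m^\times$ is {\it admissible} if the following conditions hold. \smallskip

a) The Kummer character of $g$ is $\theta_i$ at the places above $\lambda_i$, and is $0$ at those above $\tau\lambda_i$. \smallskip

b) Every zero or pole of $g$ outside $\Sigma$ is silent. \smallskip

c) The function $f=g/g^\tau$ has a simple zero. \medskip

Fix an admissible $g$. Let $\chi:G_{K_m}\to\Z/n$ be the Kummer character of $f$ and let $L=K_m(\sqrt[n]{f})$. By c), $L/K_m$ has degree $n$. Since $f^\tau=1/f$, we have $\chi^\tau=-\chi$. By a), $\chi$ equals $\theta_i$ above $\lambda_i$ and $-\theta_i^\tau$ above $\tau\lambda_i$. Moreover,
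$$\chi\textrm{ is trivial at the places above }B.\eqno{(3.1)}$$
Indeed, a place $v\in B$ has degree $1$ in $F_m$ and is inert in $K_m$. Write $g=t^j\varepsilon$, where $t\in F_m$ is a uniformizer at $v$ and $\varepsilon$ is a unit. Then $f\equiv\varepsilon^{1-q^m}$ (mod $v$), and $n$ divides $1-q^m$. \medskip

Let $A$ be the kernel of the trace map $\Res_{L/K_m}E\to E$. For a suitable generator $\sigma$ of $\Gal(L/K_m)$, put
$$R=\Z[\sigma]/(1+\sigma+\cdots+\sigma^{n-1}),\qquad\pi=\sigma-1,$$
so that $R/\pi R=\Z/n$. Over a separable closure, $A$ is the abelian variety $E\otimes R$, and $\gamma\in G_{K_m}$ acts on its points as $\gamma\otimes\sigma^{\chi(\gamma)}$. The fixed points of $\sigma$ in $\Res_{L/K_m}E$ form the diagonal copy of $E$, on which the trace is multiplication by $n$. Thus $A[\pi]=M$. By Shapiro's lemma, the composite
$$H^1(K_m,M)\to H^1(K_m,A)\to H^1(K_m,\Res_{L/K_m}E)=H^1(L,E)\eqno{(3.2)}$$
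is induced by restriction to $L$, and the same is true locally. Finally, expanding $((1+\pi)^n-1)/\pi=0$ gives $n(1+\frac{n-1}{2}\pi)\in\pi^2R$. The second factor is a unit modulo $\pi^2$, so
$$n\in\pi^2R.\eqno{(3.3)}$$

\noindent {\bf Proposition 3.1.} {\it If $s\in H^1(K_m,M)$ maps to $0$ in $H^1(K_{m,w},A)$ for every place $w$, then $s\in\langle c_0\rangle$.} \medskip

\noindent {\it Proof.} We check the conditions of Lemma 2.5. By the local form of (3.2), the restriction of $s$ to each completion of $L$ lies in the Kummer image. Together with (3.1), this gives the condition above $B$. It also shows that $s$ is unramified at the places outside $\Sigma$ where $\chi$ is unramified. The remaining places outside $\Sigma$ are silent, by b), and there $s$ is locally $0$. \medskip

Now let $w$ lie above $\lambda_i$ or $\tau\lambda_i$. The localization of $s$ is $\delta(P)$ for some $P\in A(K_{m,w})$, where $\delta$ is the connecting map for the isogeny $\pi$. The compact group $A(K_{m,w})$ has an open pro-$p$ subgroup, so we may take $P$ to have $\ell$-power order. Since $E$ has good reduction and $\chi$ is totally ramified at $w$, some element of inertia acts on $A[\ell^\infty]$ as $\sigma$. Therefore $P\in A[\pi]=M$. Choose $\tilde P$ with $\pi\tilde P=P$. By (3.3), $\tilde P$ lies in $A[n]=M\otimes R$, where the decomposition group acts through $\sigma^\chi$. Hence
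$$\gamma\tilde P-\tilde P=\big((1+\pi)^{\chi(\gamma)}-1\big)\tilde P=\chi(\gamma)P.$$
Thus $\delta(P)=\chi\otimes P$, and (2.4) holds at $w$. $\square$ \bigskip

Let $U_g$ be the complement in $U_0\otimes\F_{q^{2m}}$ of the zeros and poles of $g$ and $g^\tau$. \bigskip

\noindent {\bf Corollary 3.2.} {\it For every nontrivial character $\psi:\Z/n\to\Qlb^\times$,}
$$\dim H^1(U_g,V_\ell E\otimes(\psi\circ\chi))\le1.$$

\noindent {\it Proof.} Put $T=T_\ell A$ and $V=V_\ell A$. Multiplication by $\pi^{-1}$ identifies $T/\pi T$ with $M\subset V/T$, so there is an injection
$$H^1(U_g,T)/\pi H^1(U_g,T)\to H^1(U_g,M)\subset H^1(K_m,M).$$
For every place $w$ we have $H^1(K_{m,w},V)=0$. This follows from local duality and the Euler characteristic formula, since $A$ and its dual have finite $\ell$-power torsion over $K_{m,w}$. The map $T\to M\subset A$ factors through $V$, so Proposition 3.1 shows that the image of the injection lies in $\langle c_0\rangle$. The ring $R_\ell=R\otimes\Z_\ell$ is local, and by Nakayama's lemma $H^1(U_g,T)$ is a cyclic $R_\ell$-module. Now tensor with $\Qlb$ and decompose under $\sigma$. $\square$ \bigskip

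We need the following case of the Gross-Zagier-Zhang formula, which Qiu proved in all characteristics. \bigskip

\noindent {\bf Theorem 3.3.} (Qiu [14].) {\it Let $E$ be an elliptic curve over a global function field $F'$, with split multiplicative reduction at a set $B$ of odd cardinality and good reduction elsewhere. Let $K'/F'$ be a separable quadratic extension in which the places of $B$ are inert. Let $\xi$ be an idele class character of $K'$ of finite order, which is trivial on the ideles of $F'$ and at the places above $B$. Then $L(E/K',\xi,s)$ vanishes to odd order at $s=1$. If the order is $1$, then $\xi$ occurs in $E(K'^{ab})\otimes\mathbb{C}$.} \medskip

To obtain this from [14, Theorem 1.2.1], take the incoherent quaternion algebra ramified exactly at $B$, and any place $\infty\in B$. The automorphic representation of $E$ is Steinberg at $B$ and is an unramified principal series elsewhere, so $E$ is parametrized by the associated modular curves. At $v\in B$ the Jacquet-Langlands transfer is the trivial representation, and $\xi_v=1$. By the theorem of Tunnell and Saito [18], [15], the set of places singled out by the local root numbers in [14, \S1.3] is therefore $B$. Consequently the sign is $(-1)^{|B|}=-1$, and the local periods in the formula are nonzero on suitable vectors. The formula then expresses the height pairing of the $\xi$- and $\xi^{-1}$-components of Heegner points as a nonzero multiple of $L'(E/K',\xi,1)$. \medskip

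From now on we fix an isomorphism $\Qlb\cong\mathbb{C}$. \bigskip

\noindent {\bf Proposition 3.4.} {\it Let $g$ be admissible, and suppose that $L(E/K_m,\psi\circ\chi,s)$ vanishes to order at most $1$ at $s=1$, for every $\psi\ne1$. Then $c_0$ maps to $0$ in $H^1(L,E)$.} \medskip

\noindent {\it Proof.} The character $\xi=\psi\circ\chi$ has odd order and satisfies $\xi^\tau=\xi^{-1}$, so it is trivial on the ideles of $F_m$. By (3.1), Theorem 3.3 applies to $K_m/F_m$ and $\xi$. Hence every nontrivial character of $\Gal(L/K_m)$ occurs in $E(L)\otimes\mathbb{C}$, and so in $A(K_m)\otimes\mathbb{C}$. It follows that the finitely generated $R_\ell$-module $\Lambda=A(K_m)\otimes\Z_\ell$ is faithful. \medskip

By Proposition 3.1, the connecting map $\delta$ embeds $\Lambda/\pi\Lambda=A(K_m)/\pi A(K_m)$ in $\langle c_0\rangle$. Thus $\Lambda$ is cyclic, by Nakayama's lemma. Being faithful, it is isomorphic to $R_\ell$, and so $\Lambda/\pi\Lambda$ has order $n$. Therefore $c_0\in\delta(A(K_m))$, and (3.2) gives the assertion. $\square$

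\section{A twist with semisimple Frobenius.}

It remains to find a function $g$ to which Proposition 3.4 applies. We start with a single function, which will serve as the base point of a family. We regard $\Sigma$ as a reduced divisor of $K$, and take degrees over $\F_{q^2}$. \bigskip

\noindent {\bf Lemma 4.1.} {\it There is a function $g_0\in K^\times$ satisfying condition a), whose divisor is $\mathfrak{q}-D$, where $D$ is supported on $\Sigma$ and $\mathfrak{q}\notin\Sigma$ is a silent place with $\deg\mathfrak{q}\ge\deg\Sigma+2g_X+1$.} \medskip

\noindent {\it Proof.} By weak approximation, choose $g_1\in K^\times$ satisfying a), and let $\mathfrak{a}$ be the part of its divisor outside $\Sigma$. Consider the ring of functions in $K$ which are regular outside $B$, and its ray class group modulo the product of the $\lambda_i$ and $\tau\lambda_i$. This group is finite. Let $H/K$ be its class field, and let $\gamma\in G_K$ restrict to the Artin symbol of $\mathfrak{a}$. \medskip

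By Lemma 2.1, some $\gamma_0\in G_K$ is trivial on $H$ and acts as $-1$ on $E[\ell]$. Since $\gamma$ has determinant $1$ on $E[\ell]$, at least one of $\gamma$ and $\gamma\gamma_0$ does not have the eigenvalue $1$. The Chebotarev theorem now gives infinitely many silent places $\mathfrak{q}$ in the ray class of $\mathfrak{a}$. Take one of large degree. Outside $B$, the divisor $\mathfrak{q}-\mathfrak{a}$ is that of a function $g_2$ which is congruent to $1$ at the $\lambda_i$ and $\tau\lambda_i$. This function is an $n$-th power at those places, so we may take $g_0=g_1g_2$. $\square$ \bigskip

Consider the affine space
$$\mathbb{A}=g_0+H^0(X\otimes\F_{q^2},\mathcal{O}(D-\Sigma))$$
over $\F_{q^2}$. If $g\in\mathbb{A}(k)$, then $g/g_0$ takes the value $1$ at every point of $\Sigma$. Hence the divisor of $g$ is $Z_g-D$, where $Z_g$ is an effective divisor on $U_0$ of degree $\deg\mathfrak{q}$. Also $\deg(D-\Sigma)\ge2g_X+1$. For every power $Q$ of $q^2$, the Riemann-Roch theorem therefore shows that the affine map
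$$\mathbb{A}(\F_Q)\to\F_Q^2,\quad g\mapsto(g(x),g(y)),\quad\textrm{is onto for distinct }x,y\in U_0(\F_Q).\eqno{(4.1)}$$

The divisors $Z_g$ form a scheme which is finite and flat over $\mathbb{A}$, and \'etale over an open subset $\mathbb{A}_1$ containing $g_0$. Let $\mathcal{M}$ be the direct image of $E[\ell]$ from this scheme to $\mathbb{A}_1$. It is a lisse $\F_\ell$-sheaf. For $g\in\mathbb{A}_1(\F_{q^{2m}})$, the Frobenius invariants of its stalk at $g$ are $H^0(Z_g,E[\ell])$. So $g$ satisfies condition b) if and only if these invariants are $0$. \medskip

Put $\mathcal{T}_1=\Res_{\F_{q^2}/\F_q}\mathbb{A}_1$. This is a smooth, geometrically irreducible variety over $\F_q$, and
$$\mathcal{T}_1'=\mathcal{T}_1\otimes\F_{q^2}=\mathbb{A}_1\times\mathbb{A}_1^\tau.$$
For odd $m$, a point of $\mathcal{T}_1(\F_{q^m})$ is a function $g\in\mathbb{A}_1(\F_{q^{2m}})$, and the corresponding point of $\mathcal{T}_1'$ is $(g,g^\tau)$. We pull $\mathcal{M}$ back to $\mathcal{T}_1'$ by the first projection. \medskip

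Let $\mathcal{V}$ be the $\Qlb$-sheaf on $U_0$ which is dual to $V_\ell E$. It is pure of weight $1$, and geometrically irreducible by Lemma 2.1. Put
$$Y=\{(x,g,h)\in U_0\times\mathcal{T}_1':\ g(x)h(x)\ne0\},$$
with projection $\phi:Y\to\mathcal{T}_1'$. For $\psi\ne1$, let $\mathcal{K}_\psi$ be the Kummer sheaf on $Y$ attached to $\psi$ and the function $g(x)/h(x)$. The sheaves $R^i\phi_!(\mathcal{V}\otimes\mathcal{K}_\psi)$ vanish for $i\ne1$. \medskip

Choose a dense open subset $\mathcal{T}\subset\mathcal{T}_1$ so that, over $\mathcal{T}'=\mathcal{T}\otimes\F_{q^2}$, the divisors $Z_g$ and $Z_h$ are disjoint and all the sheaves $R^1\phi_!(\mathcal{V}\otimes\mathcal{K}_\psi)$ are lisse. This is possible by (4.1) and constructibility. We do not require that $g_0\in\mathcal{T}$. By Deligne [4, 3.3.1 and 3.4.1], $R^1\phi_!(\mathcal{V}\otimes\mathcal{K}_\psi)$ is mixed of integral weights $\le2$ and has a weight filtration by lisse subsheaves on $\mathcal{T}'$. Let $\mathcal{H}_\psi$ be its quotient of weight $2$. \bigskip

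\noindent {\bf Lemma 4.2.} {\it The sheaf $\mathcal{H}_\psi$ is zero or geometrically irreducible.} \medskip

\noindent {\it Proof.} We use Katz's mean square criterion (cf.\ [6, Ch.\ 7]). If $\mathcal{G}$ is lisse and pure of weight $w$ on a smooth, geometrically irreducible variety $Z$ of dimension $d$ over $\F_{q^2}$, then
$$\limsup_{Q\to\infty}\ Q^{-d-w}\sum_{z\in Z(\F_Q)}|\mathrm{tr}(\Fr_z\,|\,\mathcal{G})|^2=\dim\mathrm{End}_{Z\otimes k}(\mathcal{G}).\eqno{(4.28)}$$
Indeed, $\mathcal{G}$ is geometrically semisimple [4, 3.4.1]. In the trace formula for $\mathcal{G}\otimes\mathcal{G}^\vee$, the group $H_c^{2d}$ has the dimension on the right and eigenvalues of absolute value $Q^d$, while the other groups contribute $O(Q^{d-1/2})$. \medskip

Let $a_x$ be the trace of Frobenius on $\mathcal{V}$ at $x\in U_0(\F_Q)$. The criterion, applied to $\mathcal{V}$, gives $\sum_x|a_x|^2\le(1+o(1))Q^2$. The trace on $\mathcal{H}_\psi$ at $(g,h)\in\mathcal{T}'(\F_Q)$ is $-W(g,h)+O(Q^{1/2})$, where
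$$W(g,h)=\sum_{x\in U_0(\F_Q)}a_x\,\kappa(g(x))\,\overline{\kappa(h(x))}.$$
Here $\kappa$ is a nontrivial character of $\F_Q^\times$, with $\kappa(0)=0$. Expand $|W(g,h)|^2$ as a sum over pairs $(x,y)$, and sum over all $g\in\mathbb{A}(\F_Q)$. The terms with $x\ne y$ vanish by (4.1), so
$$\sum_{g\in\mathbb{A}(\F_Q)}|W(g,h)|^2\le|\mathbb{A}(\F_Q)|\sum_x|a_x|^2.$$
Now sum over $h$ and discard the points outside $\mathcal{T}'$. It follows that the limit superior in the criterion is at most $1$ for $\mathcal{G}=\mathcal{H}_\psi$. $\square$ \bigskip

The next lemma rests on a standard fact about reductive groups, whose proof we include. \bigskip

\noindent {\bf Lemma 4.3.} {\it Let $\rho$ be a continuous, finite-dimensional, semisimple $\Qlb$-representation of a profinite group $\Pi$. Then every nonempty open subset of $\Pi$ contains a nonempty open subset on which $\rho(\gamma)$ is semisimple.} \medskip

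\noindent {\it Proof.} Let $G$ be the Zariski closure of $\rho(\Pi)$. Its identity component $G^\circ$ is reductive. Since all unipotent elements lie in $G^\circ$, every component has the form $sG^\circ$, with $s$ semisimple. The identity component $J$ of the centralizer of $s$ is reductive [17]. Consider the map
$$G^\circ\times J\to sG^\circ,\qquad(x,z)\mapsto xszx^{-1}.$$
Its differential at $(1,1)$ is onto, because $\mathrm{Lie}\,G$ is the sum of the kernel and the image of $\mathrm{Ad}(s^{-1})-1$. So the map is dominant. The semisimple elements $z$ contain a dense open subset of $J$, and $sz$ is semisimple for such $z$. Hence $G$ has a dense open subset $G^*$ consisting of semisimple elements. \medskip

If $\Pi_0$ is an open subgroup of $\Pi$, the Zariski closure of $\rho(\gamma\Pi_0)$ is a union of components of $G$. Thus every coset $\gamma\Pi_0$ meets the open set $\rho^{-1}(G^*)$. $\square$ \bigskip

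\noindent {\bf Proposition 4.4.} {\it There are an integer $m\equiv1$ (mod $N$) and an admissible $g\in K_m^\times$ such that $(g,g^\tau)\in\mathcal{T}'(\F_{q^{2m}})$, and such that Frobenius acts semisimply on the stalk of every $\mathcal{H}_\psi$ at this point.} \medskip

\noindent {\it Proof.} Put $\Pi=\pi_1(\mathcal{T})$, with its degree map to $\hat{\Z}$. The subgroup of elements of even degree is $\Pi'=\pi_1(\mathcal{T}')$. The set
$$O=\{\gamma\in\Pi:\ \deg\gamma\equiv1\ (\textrm{mod}\ N),\ \ \gamma^2\textrm{ has no nonzero fixed vector in }\mathcal{M}\}$$
is open. It is the inverse image, under the surjection $\Pi\to\pi_1(\mathcal{T}_1)$, of the set defined by the same conditions in $\pi_1(\mathcal{T}_1)$. The latter set contains a Frobenius element of $g_0\in\mathcal{T}_1(\F_q)$, because $\mathfrak{q}$ is silent. So $O$ is not empty. \medskip

By Lemma 4.2, the representation $\rho=\mathrm{Ind}_{\Pi'}^{\Pi}\bigoplus_\psi\mathcal{H}_\psi$ is semisimple. Frobenius elements of closed points are dense in $\Pi$ [16]. By Lemma 4.3, some closed point of $\mathcal{T}$ has a Frobenius element $\gamma\in O$ for which $\rho(\gamma)$ is semisimple. Its degree $m$ is congruent to $1$ modulo $N$, and in particular is odd. There is thus a single point $(g,g^\tau)$ of $\mathcal{T}'$ above it, with residue field $\F_{q^{2m}}$ and Frobenius element $\gamma^2$. This element acts semisimply on each $\mathcal{H}_\psi$. \medskip

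Condition a) holds because $g/g_0$ takes the value $1$ on $\Sigma$. Condition b) holds because $\gamma\in O$. Condition c) holds because $Z_g$ is reduced, nonempty and disjoint from $Z_{g^\tau}$. $\square$ \bigskip

\noindent {\it Proof of Theorem 2.} Take $m$ and $g$ as in Proposition 4.4, and put $Q=q^{2m}$. The fibre of $Y$ over $(g,g^\tau)$ is the curve $U_g$ of Section 3. As $\psi$ varies, the functions
$$\det\big(1-Q^{-s}\Fr_Q\ |\ H^1_c(U_g\otimes k,\mathcal{V}\otimes\mathcal{K}_\psi)\big)$$
run through the $L$-functions of Proposition 3.4, with the Euler factors outside $U_g$ removed. Those factors are finite and nonzero at $s=1$, since their Frobenius eigenvalues have weight at most $1$. The order of vanishing at $s=1$ is therefore the dimension of the generalized eigenspace of $\Fr_Q$ for the eigenvalue $Q$. \medskip

This eigenvalue has weight $2$, so its generalized eigenspace injects into the stalk of $\mathcal{H}_\psi$, where $\Fr_Q$ is semisimple. Hence it is the true eigenspace. By Poincar\'e duality and the Hochschild-Serre sequence, its dimension is
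$$\dim H^1(U_g\otimes k,V_\ell E\otimes\mathcal{K}_\psi^{-1})^{\Fr_Q}=\dim H^1(U_g,V_\ell E\otimes\mathcal{K}_\psi^{-1}),$$
which is at most $1$, by Corollary 3.2. Proposition 3.4 now shows that $c_0$ maps to $0$ in $H^1(L,E)$. Thus $c$ splits over $Lk=\bar F(\sqrt[n]{f})$. $\square$

\section{P\'al's conjecture for function fields.}

Let $F_0$ be a global function field of characteristic $p$, and let $\Omega$ be its maximal prosolvable Galois extension. Then $\Omega$ contains $k$ and has no nontrivial solvable Galois extension. \bigskip

\noindent {\bf Proposition 5.1.} {\it If $E$ is an elliptic curve over $\Omega$ and $\ell\ne p$ is prime, then $H^1(\Omega,E)[\ell]=0$.} \medskip

\noindent {\it Proof.} Let $c\in H^1(\Omega,E)[\ell]$, and lift it to $s\in H^1(\Omega,E[\ell])$. If $G_\Omega$ acts on $E[\ell]$ through a solvable group, then it acts trivially, and $s\in\Hom(G_\Omega,E[\ell])=0$. \medskip

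Assume then that the image is not solvable. The same is true over any subfield of $\Omega$ over which $E$ is defined. Also $j(E)\notin k$, for otherwise $E$ would be a twist of a curve over $k$, and the image would lie in its geometric automorphism group, which is solvable. \medskip

The groups $GL_2(\F_3)$ and $GL_2(\Z/4)$ are solvable, so the points of $E[3]$, or of $E[4]$ if $p=3$, are rational over $\Omega$. Choose a finite extension $\bar F\subset\Omega$ of $kF_0$ over which $E$, $s$ and these points are defined. By Raynaud's criterion, $E$ is semistable over $\bar F$. We now enlarge $\bar F$ twice inside $\Omega$. \medskip

The class $s$ is unramified, and hence locally trivial, at all but finitely many places of $\bar F$. At each remaining place, inertia acts unipotently on $E[\ell]$. Its affine action defined by $s$ therefore factors through a group of order dividing $\ell^3$, and $s$ vanishes over the unique extension of degree $\ell^3$ of the completion. Adjoin an $\ell^3$-th root of a function with simple zeros at these places. Then $s$ is locally trivial everywhere, so $c\in\Sha(E/\bar F)$. \medskip

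Since $j(E)$ has a pole, the number $b$ of bad places is positive. By weak approximation there is a separable quadratic extension of $\bar F$ (an Artin-Schreier extension if $p=2$) which is ramified at exactly one of these $b$ places. Over this extension $E$ has $2b-1$ bad places. Theorem 2 now splits $c$ in a cyclic extension, and this extension lies in $\Omega$. $\square$ \bigskip

\noindent {\bf Lemma 5.2.} {\it a) If $F$ has characteristic $p$ and $E$ is an elliptic curve over $F^{sol}$, then $H^1(F^{sol},E)[p]=0$.} \smallskip

\noindent {\it b) If $p\le3$ and $E$ is an elliptic curve over $\Omega$, then $H^1(\Omega,E)[p]=0$.} \medskip

\noindent {\it Proof.} a) The field $F^{sol}$ is perfect, so multiplication by $p$ is onto on the points of $E$ over its separable closure. The kernel has order $1$ or $p$. Since $F^{sol}$ has no nontrivial abelian extension, the Galois action on this kernel is trivial and its $H^1$ vanishes. \medskip

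b) Let $C$ be a torsor whose class is killed by $p$. Then $C$ has a rational divisor class of degree $p$. The Brauer group of $\Omega$ vanishes by Tsen's theorem, so this class comes from a line bundle on $C$. If $p=3$, the bundle embeds $C$ as a smooth plane cubic. If $p=2$, it gives a map of degree $2$ to $\mathbb{P}^1$, which is separable because $C$ has genus one. In both cases the general member of the linear system is geometrically reduced. As $\Omega$ is infinite, $C$ has a point in a separable extension of degree at most $3$, and every such extension equals $\Omega$. $\square$ \bigskip

\noindent {\it Proof of Theorem 1.} The curve $C$ descends to a finite extension $F_0$ of $\F_p(t)$ inside $F$, and we can choose $F_0$ so that the period is unchanged. Let $E$ be the Jacobian and $c\in H^1(F_0,E)$ the class of $C$. With $\Omega$ as above, we have $\Omega\subset F^{sol}$. The component of $c$ of order prime to $p$ vanishes over $\Omega$, by Proposition 5.1. The $p$-primary component vanishes over $F^{sol}$, by Lemma 5.2a). Hence $C(F^{sol})\ne\emptyset$. \medskip

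If the period is prime to $p$, or if $p\le3$, then Proposition 5.1 and Lemma 5.2b) show that $c$ already vanishes over $\Omega$. So $C$ has a point in a finite solvable Galois extension $L_0/F_0$, and $L_0F/F$ is the required extension. $\square$ \bigskip

Combining Theorem 1 with P\'al's theorem [12] for the genera $0$, $2$, $3$ and $4$ gives the following. \bigskip

\noindent {\bf Corollary.} {\it Every curve of genus at most $4$ over an algebraic extension of $\F_p(t)$ has a solvable point.} \bigskip

The proof uses the Frobenius of the constant field to produce the sign $-1$, and it uses the modularity of $E$ to produce points. It therefore says nothing about the conjecture over $\mathbb{C}(t)$, or over fields of transcendence degree greater than one over $\F_p$.

\section{References}

\noindent [1] M. \c{C}iperiani and A. Wiles, Solvable points on genus one curves, Duke Math. J. 142 (2008), 381-464. \medskip

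\noindent [2] P. L. Clark, Abelian points on algebraic curves, arXiv:math/0604263. \medskip

\noindent [3] J.-L. Colliot-Th\'el\`ene, A. N. Skorobogatov and P. Swinnerton-Dyer, Hasse principle for pencils of curves of genus one whose Jacobians have rational 2-division points, Invent. Math. 134 (1998), 579-650. \medskip

\noindent [4] P. Deligne, La conjecture de Weil II, Publ. Math. IH\'ES 52 (1980), 137-252. \medskip

\noindent [5] J. Igusa, Fibre systems of Jacobian varieties III, Amer. J. Math. 81 (1959), 453-476. \medskip

\noindent [6] N. M. Katz, {\it Rigid Local Systems}, Annals of Math. Studies 139, Princeton University Press, 1996. \medskip

\noindent [7] N. M. Katz, {\it Twisted $L$-Functions and Monodromy}, Annals of Math. Studies 150, Princeton University Press, 2002. \medskip

\noindent [8] B. Mazur and K. Rubin, Finding large Selmer rank via an arithmetic theory of local constants, Ann. of Math. 166 (2007), 579-612. \medskip

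\noindent [9] B. Mazur and K. Rubin, Diophantine stability (with an appendix by M. Larsen), Amer. J. Math. 140 (2018), 571-616. \medskip

\noindent [10] J. S. Milne, {\it \'Etale Cohomology}, Princeton University Press, 1980. \medskip

\noindent [11] J. S. Milne, {\it Arithmetic Duality Theorems}, Academic Press, 1986. \medskip

\noindent [12] A. P\'al, Solvable points on projective algebraic curves, Canad. J. Math. 56 (2004), 612-637. \medskip

\noindent [13] A. P\'al, Solvable points on genus-one curves over local fields, J. Inst. Math. Jussieu 12 (2013); arXiv:1202.2548. \medskip

\noindent [14] C. Qiu, The Gross-Zagier-Zhang formula over function fields, Math. Ann. 384 (2022); arXiv:1903.02092. \medskip

\noindent [15] H. Saito, On Tunnell's formula for characters of $GL(2)$, Compositio Math. 85 (1993), 99-108. \medskip

\noindent [16] J.-P. Serre, Zeta and $L$ functions, in: {\it Arithmetical Algebraic Geometry}, Harper and Row, New York, 1965, pp. 82-92. \medskip

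\noindent [17] R. Steinberg, {\it Endomorphisms of Linear Algebraic Groups}, Memoirs Amer. Math. Soc. 80, 1968. \medskip

\noindent [18] J. Tunnell, Local $\epsilon$-factors and characters of $GL(2)$, Amer. J. Math. 105 (1983), 1277-1307. \medskip

\noindent [19] D. Ulmer, Geometric non-vanishing, Invent. Math. 159 (2005), 133-186. \medskip

\noindent [20] D. Ulmer, $L$-functions with large analytic rank and abelian varieties with large algebraic rank over function fields, Invent. Math. 167 (2007), 379-408.

\end{document}
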